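# The spectral gap of Kac's walk on SO(n) and U(n) on an arbitrary graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caputo showed that the spectral gap of the Kac walk on the complete graph is determined by the three-particle system. We extend this reduction to arbitrary weighted graphs, with a bound that is optimal on every graph. It determines the gap of Kac's walk on the groups SO(n) and U(n) for arbitrary edge weights: the gap is attained by a polynomial of degree at most two in the squared moduli of the entries of one column. For U(n), this proves the Alon–Puder conjecture for all weighted graphs. For hypergraphs we prove an exact formula, which shows that the Alon–Puder conjecture follows from Caputo's conjecture on block shuffles. We also obtain an asymptotically sharp bound for momentum- and energy-conserving collisions on arbitrary graphs.

## 1. Introduction

### 1.1 Setting

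Let $n\ge3$. A *block* is a set $B\subseteq[n]$ with $|B|\ge2$, and $E$ is the set of blocks of size two, called *pairs*. A *weighted hypergraph* is a family of weights $w_B\ge0$. It is a *graph* if $w$ is supported on $E$.

In any orthogonal representation of $S_n$, let $S_B$ be the average over the permutations of $B$, and put
$$A=\sum_B w_B(I-S_B).$$
Let $\lambda_{\rm IP}$ be the second smallest eigenvalue of $A$ in the regular representation (the interchange process, or block shuffle). Let $\lambda_{\rm RW}$ be the second smallest eigenvalue in $\mathbb R^n$ (the random walk). Then $\lambda_{\rm IP}\le\lambda_{\rm RW}$, and in every representation
$$A\ge\lambda_{\rm IP}\quad\text{on the orthogonal complement of the invariant vectors.}\tag{1}$$
Caputo, Liggett and Richthammer [CLR] proved Aldous' conjecture:
$$\lambda_{\rm IP}=\lambda_{\rm RW}\quad\text{for every weighted graph.}\tag{2}$$
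Caputo's conjecture, that (2) holds for all hypergraphs, is open. See [BC, AKP] for special cases.

Let $G$ be $\mathrm{SO}(n)$ or $\mathrm U(n)$. Let $G_B$ be the copy of $\mathrm{SO}(|B|)$, respectively $\mathrm U(|B|)$, acting on the coordinates in $B$. Kac's walk on $G$ has generator $-\Delta$, where
$$\Delta=\sum_Bw_B(I-P_B),\qquad P_Bf(g)=\int_{G_B}f(Ug)\,dU .$$
Write $\operatorname{gap}_G$ for its spectral gap on $L^2(G)$.

The first column of $g$ performs Kac's walk on the sphere. The polynomials of degree at most two in the *energies* $\eta_i=|g_{i1}|^2$ form an invariant space of dimension $\binom{n+1}2$. Write $\lambda_2^G$ for the gap on this space. For $\mathrm U(n)$ it is the gap of the two-particle KMP process [AP, CQS].

### 1.2 Previous results

**Complete graph.** For $w_e=1/n$, Janvresse [J] proved a uniform gap on the sphere. Carlen, Carvalho and Loss [CCL] and Maslen [M] found the value $(n+2)/(4n)$, on the sphere and on $\mathrm{SO}(n)$. Caputo [C] proved, for general binary collision processes on this graph, that the $n$-particle gap $\lambda(n)$ satisfies
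$$\lambda(n)\ge(3\lambda(3)-1)\Big(1-\frac2n\Big)+\frac1n,\tag{3}$$
with equality for the Kac walk. Sasada [S] transferred such bounds to lattice boxes by comparison.

**Arbitrary weights, energies only.** Kim, Quattropani and Sau [KQS] compared the gap of the energy process with $\lambda_{\rm RW}$. Caputo, Quattropani and Sau [CQS] then proved that this gap is attained in degree at most two, on every hypergraph. This concerns functions of $\eta$, a small subspace of $L^2(G)$.

**Arbitrary weights, whole group.** Alon and Puder [AP, Conjecture 1.14] conjectured that
$$\operatorname{gap}_{\mathrm U(n)}=\lambda_2^{\mathrm U(n)}.$$
They proved this when $w_B$ depends only on $|B|$, and when $w$ is supported on blocks of size at least $n-1$. The paper [CQS] settles their weaker Conjecture 1.15, on the KMP process, and states that it does not address the conjecture on the group.

### 1.3 New results

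**Theorem 1.** *Let $G=\mathrm{SO}(n)$ or $\mathrm U(n)$, with $n\ge3$. For every weighted graph,*
$$\operatorname{gap}_G=\lambda_2^G .$$
*For every weighted hypergraph,*
$$\operatorname{gap}_G=\min\{\lambda_{\rm IP},\lambda_2^G\}.$$

Thus the Alon–Puder conjecture and its orthogonal analogue hold for all weighted graphs. Since $\lambda_2^G\le\lambda_{\rm RW}$, they also hold for every hypergraph that satisfies Caputo's conjecture. We do not prove the Alon–Puder conjecture for all hypergraphs. Theorem 1 shows that what remains is exactly the finite-dimensional inequality $\lambda_{\rm IP}\ge\lambda_2^{\mathrm U(n)}$.

Theorem 1 comes from a general extension of (3). A *collision system* is a real Hilbert space $H$ with an orthogonal action of $S_n$ and orthogonal projections $P_e$, $e\in E$, such that:

1. $\sigma P_e\sigma^{-1}=P_{\sigma e}$ for all $\sigma\in S_n$;
2. the transposition $(ij)$ fixes every vector in the range of $P_{ij}$;
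3. $P_e$ and $P_{e'}$ commute when $e\cap e'=\varnothing$.

All homogeneous binary collision processes of [C] are of this form.

Let $P_B$ be the orthogonal projection onto $\bigcap_{e\subseteq B}\operatorname{ran}P_e$. Put $H_0=\operatorname{ran}P_{[n]}$ and $\Delta=\sum_Bw_B(I-P_B)$. Let $\operatorname{gap}$ be the bottom of the spectrum of $\Delta$ on $H_0^\perp$.

Throughout, $\beta\in[0,1/4]$, and
$$D_e=I-P_e,\qquad K_r=\sum_{e\subseteq[r]}D_e,\qquad \kappa_r=1+2(r-2)\beta .$$
For $3\le r\le n$, our local hypothesis is
$$\|K_rh\|^2\ge\kappa_r\langle h,K_rh\rangle\quad\text{for all $S_n$-invariant }h\in H.\tag{L$_r$}$$
In the setting of (3), condition $(\mathrm L_3)$ holds whenever $1+2\beta\le3\lambda(3)$.

Let $\mu_\beta$ be the smallest eigenvalue of the explicit $\binom n2\times\binom n2$ matrix defined in (6) below. It depends only on $w$ and $\beta$.

**Theorem 2.** *Suppose a collision system satisfies $(\mathrm L_3)$. For every weighted graph,*
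$$\operatorname{gap}\ \ge\ \min\{\lambda_{\rm RW},\mu_\beta\}\ \ge\ \frac{2\kappa_n}{n}\,\lambda_{\rm RW}.\tag{4}$$
*For every weighted hypergraph, provided $\beta\le1/6$ or $n\notin\{4,5\}$,*
$$\operatorname{gap}\ge\min\{\lambda_{\rm IP},\mu_\beta\}.\tag{5}$$

If $1/3\le\lambda(3)\le1/2$, then (4) gives, on any graph,
$$\operatorname{gap}\ge2\lambda_{\rm RW}\Big[(3\lambda(3)-1)\Big(1-\frac2n\Big)+\frac1n\Big].$$
The complete graph with $w_e=1/n$ has $\lambda_{\rm RW}=1/2$, which recovers (3). For each $\beta\in(0,1/4)$, there is a system that attains the first bound in (4) on every graph (Section 6).

The groups correspond to $\beta=1/8$ and $\beta=1/6$. So on every graph
$$\frac{n+2}{2n}\lambda_{\rm RW}\le\operatorname{gap}_{\mathrm{SO}(n)}\le\lambda_{\rm RW},\qquad \frac{2(n+1)}{3n}\lambda_{\rm RW}\le\operatorname{gap}_{\mathrm U(n)}\le\lambda_{\rm RW}.$$

Finally, consider the physical Kac model. The state space is
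$$X_n=\Big\{v\in(\mathbb R^3)^n:\sum v_i=0,\ \sum|v_i|^2=1\Big\},$$
with the uniform measure. The projection $P_{ij}$ averages over the direction of $v_i-v_j$, keeping $v_i+v_j$ and $|v_i-v_j|$ fixed.

**Theorem 3.** *For this model, on every weighted graph with $n\ge6$ vertices,*
$$\frac23\Big(1-\frac2n\Big)\lambda_{\rm RW}\le\operatorname{gap}\le\lambda_{\rm RW}.$$

The constant $2/3$ is optimal, because the gap equals $\frac23\lambda_{\rm RW}$ on the complete graph [CGL].

**Idea of the proof.** Every collision dominates a shuffle, so $\Delta\ge A$, and (1) controls all directions except the symmetric ones. We bound $\Delta-A$ from below using the test vectors $D_eh$, for a single symmetric vector $h$. Their Gram matrix has only three distinct entries. The two observations behind Caputo's proof of (3), positivity for disjoint pairs and the three-site inequality, constrain these entries. The constraints show that the quadratic polynomials are the worst case.

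## 2. The pair operator

Let $V=\mathbb R^E$, with the standard inner product and the natural action of $S_n$. Let $\mathbf 1_B\in V$ be the indicator of the pairs contained in $B$, and put $\mathbf 1=\mathbf 1_{[n]}$. Define
$$(Nu)_e=\sum_{|e'\cap e|=1}u_{e'},\qquad (Mu)_e=\sum_{e'\cap e=\varnothing}u_{e'},\qquad \Gamma=I+\beta N.$$

There is an orthogonal, $S_n$-invariant decomposition $V=V_0\oplus V_1\oplus V_2$. Here $V_0=\mathbb R\mathbf 1$, the space $V_1$ consists of the vectors $(\varphi_i+\varphi_j)_{ij}$ with $\sum_i\varphi_i=0$, and $V_2$ consists of the vectors with $\sum_{j\ne i}u_{ij}=0$ for all $i$. If $n=3$, then $V_2=0$ and $M=0$. The operators act on these spaces as the following scalars.

| | $V_0$ | $V_1$ | $V_2$ |
|---|---|---|---|
| $N$ | $2(n-2)$ | $n-4$ | $-2$ |
| $M$ | $\binom{n-2}2$ | $-(n-3)$ | $1$ |
| $\Gamma$ | $\gamma_0=\kappa_n$ | $\gamma_1=1+(n-4)\beta$ | $\gamma_2=1-2\beta$ |

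In particular $\Gamma$ is positive definite. Define
$$\Lambda u=Au+\sum_Bw_Bz_B\mathbf 1_B,\qquad z_B=z_B(u)=\frac{\langle\mathbf 1_B,\Gamma u\rangle}{\langle\mathbf 1_B,\Gamma\mathbf 1_B\rangle}.\tag{6}$$

The projection $S_B$ commutes with $\Gamma$ and fixes $\mathbf 1_B$. Hence $u\mapsto S_Bu-z_B\mathbf 1_B$ is an orthogonal projection for the inner product $\langle\cdot,\Gamma\cdot\rangle$. So $\Lambda$ is self-adjoint for this inner product, with spectrum in $[0,\sum_Bw_B]$. Its smallest eigenvalue $\mu_\beta$ is continuous in $\beta$.

We also use the variable $d=\Gamma u$. Let $k=|B|$. The vector $\Gamma\mathbf 1_B$ equals $\kappa_k$ on pairs inside $B$, equals $\beta(k-1)$ on pairs with one endpoint in $B$, and vanishes elsewhere. Therefore $\Gamma\Lambda\Gamma^{-1}=\sum_Bw_B(I-T_B)$, where
$$(T_Bd)_{ij}=\begin{cases}0&i,j\in B,\\ \frac1k\sum_{l\in B}d_{lj}-\beta(k-1)z_B& i\in B,\ j\notin B,\\ d_{ij}&i,j\notin B,\end{cases}\qquad z_B=\frac{\sum_{e\subseteq B}d_e}{\binom k2\kappa_k}.\tag{7}$$

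The rest of this section recasts the quadratic sector of the energy process and of its "hidden parameter" dual, as studied in [KQS, CQS]. In particular, Lemma 5(a) is a bound from those papers. We include proofs.

The *Dirichlet($\alpha$) energy process* lives on the simplex $\{\eta_i\ge0,\ \sum\eta_i=1\}$. At rate $w_B$, it replaces $(\eta_i)_{i\in B}$ by $\eta_B\,(U_i)_{i\in B}$, where $\eta_B=\sum_{i\in B}\eta_i$ and $U$ has the Dirichlet$(\alpha,\dots,\alpha)$ law.

**Lemma 4.** *The gap of this process on polynomials of degree at most two is $\min\{\lambda_{\rm RW},\mu_\beta\}$, where $\beta=\alpha/(4\alpha+2)$.*

*Proof.* On the simplex, such a polynomial is uniquely of the form $\sum_i\varphi_i\eta_i+q_d$, where $q_d=\sum_{i<j}d_{ij}\eta_i\eta_j$. On linear forms, which include the constants, $P_B$ acts by $\varphi\mapsto S_B\varphi$.

For distinct $i,j\in B$, the mean of $U_iU_j$ is
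$$\frac{\alpha}{k(k\alpha+1)}=\frac{2\beta}{k\kappa_k}.$$
So the pairs inside $B$ contribute $\beta(k-1)z_B\eta_B^2$ to $P_Bq_d$. Using $\eta_B^2=\eta_B-\eta_B\sum_{j\notin B}\eta_j$, we get
$$P_Bq_d=q_{T_Bd}+\beta(k-1)z_B\eta_B.$$
Thus $\Delta$ is block triangular, with diagonal blocks $A|_{\mathbb R^n}$ and $\Gamma\Lambda\Gamma^{-1}$. ∎

The formula $d_{ij}=\Theta_{ii}+\Theta_{jj}-2\Theta_{ij}$ identifies $V$ with the symmetric $n\times n$ matrices $\Theta$ having zero row sums. If $\Theta\succeq0$, then $\Theta$ is the Gram matrix of vectors $\theta_i$ with $\sum_i\theta_i=0$, and $d_{ij}=|\theta_i-\theta_j|^2$.

Write $\Pi_B$ for $S_B$ acting on $\mathbb R^n$, and $Q_B=I-\Pi_B$. Let $x_B\in\mathbb R^n$ be the indicator of $B$ minus the constant $k/n$. Put
$$\omega=1-4\beta,\qquad s_B=\operatorname{tr}(Q_B\Theta)=\frac1k\sum_{e\subseteq B}d_e,\qquad \rho_B=\frac{\omega s_B}{k\kappa_k}.$$
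Then $z_B=2s_B/((k-1)\kappa_k)$. We claim that $T_B$ corresponds to the map
$$\Theta\longmapsto\Pi_B\Theta\Pi_B+\rho_B\,x_Bx_B^{\mathsf T}.\tag{8}$$

By linearity it suffices to check this for $\Theta\succeq0$. The right side of (8) gives squared distance $0$ inside $B$, and leaves distances outside $B$ unchanged. For $i\in B$ and $j\notin B$, with $\bar\theta_B$ the mean of $\theta$ over $B$, it gives
$$|\bar\theta_B-\theta_j|^2+\rho_B=\frac1k\sum_{l\in B}d_{lj}-\frac{s_B}k+\rho_B .$$
This agrees with (7), because $\kappa_k-\omega=2\beta k$.

**Lemma 5.** *The operator $\Lambda$ has a $\mu_\beta$-eigenvector $u$ whose matrix $\Theta$ is positive semidefinite. Moreover:*

*(a) $\mu_\beta\ge(2\kappa_n/n)\lambda_{\rm RW}$.*

*(b) If $\mu_\beta\le\lambda_{\rm RW}$, this eigenvector satisfies*
$$\mu_\beta\operatorname{tr}(\Theta^2)\le\sum_Bw_B\Big(s_B^2+\rho_B\Big|\sum_{i\in B}\theta_i\Big|^2\Big).\tag{9}$$

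*Proof.* By (8), the operator $\sum_Bw_BT_B$ preserves the positive semidefinite cone. This cone is closed, convex and pointed, and has nonempty interior. By the Perron–Frobenius theorem for cones, the spectral radius $\sum_Bw_B-\mu_\beta$ has an eigenvector in the cone. It satisfies
$$\mu_\beta\Theta=\sum_Bw_B\big(\Theta-\Pi_B\Theta\Pi_B-\rho_Bx_Bx_B^{\mathsf T}\big).\tag{10}$$

For every $Y\succeq0$ with zero row sums, $\sum_Bw_B\operatorname{tr}(Q_BY)\ge\lambda_{\rm RW}\operatorname{tr}Y$. Taking the trace of (10) therefore gives
$$\mu_\beta\operatorname{tr}\Theta=\sum_Bw_Bs_B\Big(1-\frac{\omega(1-|B|/n)}{\kappa_{|B|}}\Big)\ge\Big(1-\omega\Big(1-\frac2n\Big)\Big)\lambda_{\rm RW}\operatorname{tr}\Theta .$$
The last prefactor equals $2\kappa_n/n$, which proves (a).

Multiplying (10) by $\Theta$ and taking the trace gives
$$\mu_\beta\operatorname{tr}(\Theta^2)=\sum_Bw_B\Big(2\operatorname{tr}(Q_B\Theta^2)-\operatorname{tr}\big((Q_B\Theta Q_B)^2\big)-\rho_B\Big|\sum_{i\in B}\theta_i\Big|^2\Big).$$
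The first terms sum to at least $2\lambda_{\rm RW}\operatorname{tr}(\Theta^2)\ge2\mu_\beta\operatorname{tr}(\Theta^2)$. Also $\operatorname{tr}((Q_B\Theta Q_B)^2)\le s_B^2$. This proves (b). ∎

## 3. The main inequality

Fix $\lambda<\lambda_{\rm IP}$ with $\lambda\le\mu_\beta$. Call $u\in V$ *admissible* if
$$u\in\mathbf 1+\mathbf 1^\perp\qquad\text{and}\qquad(\Lambda-\lambda)u\in\mathbb R\mathbf 1 .$$

Admissible vectors exist. The quadratic form $\langle u,\Gamma(\Lambda-\lambda)u\rangle$ dominates $\langle u,\Gamma(A-\lambda)u\rangle$, so by (1) it is positive definite on $\mathbf 1^\perp$. It therefore has a minimizer on $\mathbf 1+\mathbf 1^\perp$. The minimizer satisfies $\Gamma(\Lambda-\lambda)u\in\mathbb R\mathbf 1$, and so it is admissible.

Fix an admissible $u$. Put $z_B=z_B(u)$ and $y=\sum_Bw_Bz_B\mathbf 1_B$, so that
$$(A-\lambda)u+y\in\mathbb R\mathbf 1.\tag{11}$$
For $X\in\operatorname{span}\{I,N,M\}$, define
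$$F(X)=\langle u,X(A-\lambda)u\rangle+2\langle y,Xu\rangle-\sum_Bw_Bz_B^2\langle\mathbf 1_B,X\mathbf 1_B\rangle .$$
The functional $F$ is linear in $X$.

**Lemma 6.** *Let $h$ be an $S_n$-invariant vector of a collision system. Put*
$$a=\|D_{12}h\|^2,\qquad b=\langle D_{12}h,D_{13}h\rangle,\qquad c=\langle D_{12}h,D_{34}h\rangle,$$
*with $c=0$ if $n=3$. If the $S_n$-invariant component of $f\in H$ is $K_nh$, then*
$$\langle f,(\Delta-\lambda)f\rangle\ge F(aI+bN+cM).$$

*Proof.* Define $\Phi:V\to H$ by $\Phi v=\sum_ev_eD_eh$. This map commutes with $S_n$, and hence with $A$. It satisfies
$$\Phi^*\Phi=aI+bN+cM,\qquad\Phi\mathbf 1=K_nh.$$

By axiom 2, $\operatorname{ran}P_B\subseteq\operatorname{ran}S_B$. So $R_B=S_B-P_B$ is an orthogonal projection, and
$$\Delta=A+\sum_Bw_BR_B .$$
The vector $\Phi\mathbf 1_B=\sum_{e\subseteq B}D_eh$ is fixed by $S_B$ and annihilated by $P_B$. Hence it lies in the range of $R_B$. Expanding $\|R_Bf-z_B\Phi\mathbf 1_B\|^2\ge0$ and summing over $B$ gives
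$$\langle f,(\Delta-\lambda)f\rangle\ge\langle f,(A-\lambda)f\rangle+2\langle\Phi y,f\rangle-\sum_Bw_Bz_B^2\|\Phi\mathbf 1_B\|^2 .$$

The vectors $f$ and $\Phi u$ have the same invariant component $\Phi\mathbf 1$. So $f=\Phi u+f'$, with $f'$ orthogonal to all invariant vectors. The right side above then equals
$$F(\Phi^*\Phi)+2\big\langle f',\Phi\big((A-\lambda)u+y\big)\big\rangle+\langle f',(A-\lambda)f'\rangle .$$
The second term vanishes by (11). The third is nonnegative by (1). ∎

**Lemma 7.** *Let $X\in\operatorname{span}\{I,N,M\}$ act on $V_j$ as the scalar $\xi_j$. Suppose $\xi_0\ge0$, and $\xi_j/\gamma_j\le\xi_0/\gamma_0$ whenever $V_j\neq0$. Then $F(X)\ge0$. In particular, $F(\Gamma)\ge0$ and $F(N)\ge0$.*

*Proof.* By the definition of $z_B$,
$$\sum_Bw_Bz_B^2\langle\mathbf 1_B,\Gamma\mathbf 1_B\rangle=\langle y,\Gamma u\rangle .$$
Hence $F(\Gamma)=\langle u,\Gamma(\Lambda-\lambda)u\rangle\ge0$, because $\lambda\le\mu_\beta$.

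The operator $X'=(\xi_0/\gamma_0)\Gamma-X$ is positive semidefinite, commutes with $S_n$, and annihilates $\mathbf 1$. By (11), $X'y=-X'(A-\lambda)u$. Put $v=(X')^{1/2}u$, which lies in $\mathbf 1^\perp$. Then, by (1),
$$F(X')=-\langle v,(A-\lambda)v\rangle-\sum_Bw_Bz_B^2\langle\mathbf 1_B,X'\mathbf 1_B\rangle\le0 .$$
Therefore $F(X)=(\xi_0/\gamma_0)F(\Gamma)-F(X')\ge0$.

The operator $N$ satisfies the hypothesis because $t\mapsto t/(1+\beta t)$ is increasing on $[-2,\infty)$. ∎

Put $M_r=M-\frac{r-3}4N$.

**Lemma 8.** *If $(\mathrm L_r)$ holds and $F(M_r)\ge0$, then $\operatorname{gap}\ge\lambda$.*

*Proof.* Take $h,a,b,c$ as in Lemma 6. As in [C], axiom 3 gives $c=\|D_{12}D_{34}h\|^2\ge0$ when $n\ge4$. After division by $\binom r2$, condition $(\mathrm L_r)$ reads
$$a+2(r-2)b+\tbinom{r-2}2c\ge\big(1+2(r-2)\beta\big)a .$$
Equivalently, $b':=b-\beta a+\frac{r-3}4c\ge0$. So
$$aI+bN+cM=a\Gamma+b'N+cM_r$$
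is a combination with nonnegative coefficients.

By Lemmas 6 and 7, $\langle f,(\Delta-\lambda)f\rangle\ge0$ whenever the invariant component of $f$ has the form $K_nh$ with $h$ invariant. On the space of invariant vectors, $K_n$ is self-adjoint with kernel $H_0$. Hence such $f$ are dense in $H_0^\perp$. Since $\Delta$ is bounded, the lemma follows. ∎

**Proposition 9.** *Assume $(\mathrm L_r)$. If $n=3$, or if*
$$(r-1)\kappa_n\le(n-2)(n-r)(1-2\beta),\tag{12}$$
*then $\operatorname{gap}\ge\min\{\lambda_{\rm IP},\mu_\beta\}$ for every weighted hypergraph.*

*Proof.* If $n=3$, then $M_r=0$. Otherwise the eigenvalues of $M_r$ are
$$\xi_0=\tfrac12(n-2)(n-r)\ge0,\qquad\xi_1\le0,\qquad\xi_2=\tfrac12(r-1).$$
Condition (12) says that $\xi_2/\gamma_2\le\xi_0/\gamma_0$. So $F(M_r)\ge0$ by Lemma 7. Apply Lemma 8 and let $\lambda\uparrow\min\{\lambda_{\rm IP},\mu_\beta\}$. ∎

## 4. Proof of Theorem 2

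By (2) and Lemma 5(a), and since $2\kappa_n/n\le1$, it suffices to prove (5) in all the stated cases, graphs included.

For $r=3$, condition (12) holds in each of the following cases:

- $n\ge6$ and $\beta\le1/4$;
- $n=5$ and $\beta\le1/6$;
- $n=4$ and $\beta=0$.

Proposition 9 covers these cases and the case $n=3$. It remains to treat graphs with $n=5$, graphs with $n=4$, and hypergraphs with $n=4$ and $\beta\le1/6$.

### 4.1 Common setup

The weight $w_{[n]}$ adds the same constant to $\operatorname{gap}$, $\lambda_{\rm IP}$ and $\mu_\beta$, so we may assume it is zero. All blocks of positive weight then have size at most three.

We may assume $\min\{\lambda_{\rm IP},\mu_\beta\}>0$. Fix $0<\lambda<\min\{\lambda_{\rm IP},\mu_\beta\}$. We must show that $\operatorname{gap}\ge\lambda$.

Put $\beta_0=0$ if $n=4$ and $\beta_0=1/6$ if $n=5$, so that $\beta>\beta_0$. Condition $(\mathrm L_3)$ remains true when $\beta$ is decreased. If $\lambda\le\mu_{\beta_0}$, Proposition 9 applied with $\beta_0$ finishes the proof. Otherwise, by continuity, we may decrease $\beta$ so that
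$$\beta>\beta_0,\qquad\mu_\beta=\lambda<\lambda_{\rm IP}\le\lambda_{\rm RW}.$$

Let $u$ be the eigenvector of Lemma 5. The vector $d=\Gamma u$ is nonzero and has nonnegative entries, so $u$ has positive mean. Normalize it so that
$$u=\mathbf 1+u_1+u_2,\qquad u_j\in V_j .$$
Then $u$ is admissible, and $y=-(A-\lambda)u$. By Lemma 8, it suffices to prove $F(M)\ge0$. For $|B|\le3$ we have $\langle\mathbf 1_B,M\mathbf 1_B\rangle=0$, so
$$F(M)=\langle y,Mu\rangle .$$

All $z_B$ are nonnegative by (7), and $\langle y,\mathbf 1\rangle=\lambda|E|$. Hence $y/(\lambda|E|)$ is a probability vector on $E$. Write $\mathbb E$ for its expectation. By (1),
$$\langle y,u_1\rangle=-\langle u_1,(A-\lambda)u_1\rangle\le0,$$
so $\mathbb Eu_1\le0$. By the eigenvalue table for $M$, it now suffices to prove
$$\mathbb Eu_2\ge-\tbinom{n-2}2.\tag{13}$$

We deduce this from (9). Put
$$\tau=\operatorname{tr}\Theta=\frac1n\sum_ed_e=\frac{(n-1)\kappa_n}2 .$$
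For a pair $e=\{i,j\}$ we have $z_e=d_e$, and the corresponding bracket in (9) equals
$$\frac{z_e}4\big(d_e+\omega|\theta_i+\theta_j|^2\big).\tag{14}$$

### 4.2 Five sites

Here $w$ is a graph and $1/6<\beta\le1/4$. Put $\kappa=\kappa_5=1+6\beta$. Then $\tau=2\kappa$ and
$$d=\kappa\mathbf 1+(1+\beta)u_1+(1-2\beta)u_2 .$$
Write $(1+\beta)(u_1)_{ij}=\varphi_i+\varphi_j$ with $\sum_i\varphi_i=0$. From
$$5|\theta_i|^2+\tau=\sum_{j\neq i}d_{ij}=4\kappa+3\varphi_i$$
we obtain
$$|\theta_i+\theta_j|^2=\tfrac85\kappa+\tfrac65(\varphi_i+\varphi_j)-d_{ij}.$$

Since $\Theta$ has rank at most four, $\operatorname{tr}(\Theta^2)\ge\tau^2/4=\kappa^2$. Now (9), (14) and $\mathbb Eu_1\le0$ give
$$\tfrac25\kappa^2\le4\beta\big(\kappa+(1-2\beta)\mathbb Eu_2\big)+\tfrac85\omega\kappa .$$
This rearranges to
$$-4\beta(1-2\beta)\,\mathbb Eu_2\le\tfrac65(1+6\beta)(1-4\beta).$$
On $[1/6,1/4]$ we have $4\beta(1-2\beta)\ge4/9$ and $(1+6\beta)(1-4\beta)\le2/3$. Hence $\mathbb Eu_2\ge-9/5>-3$, which proves (13).

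### 4.3 Four sites

Here $\tau=\frac32(1+4\beta)$. Put
$$\zeta=\tfrac12(d+Md)=(1+4\beta)\mathbf 1+(1-2\beta)u_2,\qquad Z=\mathbb E\zeta .$$
Then $d=\zeta+u_1$, and (13) is equivalent to $Z\ge6\beta$. Suppose, for a contradiction, that $Z<6\beta$.

The vector $\zeta$ is nonnegative and is constant on each of the three perfect matchings of $[4]$. Its three values sum to $2\tau$. The smallest value is $6\beta-\delta$ for some $0<\delta\le6\beta$.

Since $\sum_i\theta_i=0$, the parallelogram law gives
$$|\theta_i+\theta_j|^2=\tau-\zeta_{ij}.$$
These three numbers are the diagonal entries of $\Theta$ in the orthonormal system $x_{\{1,2\}},x_{\{1,3\}},x_{\{1,4\}}$. One of them is $\frac32+\delta$, and the other two sum to $6\beta-\delta$. Therefore
$$\operatorname{tr}(\Theta^2)\ge\big(\tfrac32+\delta\big)^2+\tfrac12(6\beta-\delta)^2.\tag{15}$$

For a triple $B$ we have
$$s_B=(1+2\beta)z_B,\qquad\rho_B=\tfrac13\omega z_B,\qquad\Big|\sum_{i\in B}\theta_i\Big|^2=\tfrac34(\tau-s_B).$$
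In particular $s_B\le\tau$. A triple contains one pair from each perfect matching. So its bracket in (9) equals
$$\frac{z_B}4\big((3+12\beta)s_B+\omega\tau\big)=\frac{z_B}4\sum_{e\subseteq B}\big(d_e+\omega(\tau-\zeta_e)+4\beta s_B\big).\tag{16}$$

Let $t\in[0,1]$ be the fraction of the total mass of $y$ that comes from triples. By (9), (14), (16) and $\mathbb Ed\le Z$,
$$\tfrac23\operatorname{tr}(\Theta^2)\le4\beta Z+\omega\tau+4\beta\tau t .$$
Insert (15), the identity $\omega\tau=\frac32-24\beta^2$, and $Z<6\beta$. This gives
$$4\beta\tau t>12\beta^2+(2-4\beta)\delta+\delta^2.\tag{17}$$
For a graph we have $t=0$, and this is the desired contradiction.

For a hypergraph we have $\beta\le1/6$. Write $\delta=p\beta$ with $0<p\le6$. Since $2-4\beta\ge8\beta$, the right side of (17) is at least $\beta^2(12+8p+p^2)$.

On the other hand, $\zeta$ has average $1+4\beta$ over the pairs of any triple. Hence
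$$6\beta>Z\ge(1-t)(6\beta-\delta)+t(1+4\beta),$$
so $t<\delta/(1-2\beta+\delta)$. It follows that
$$4\beta\tau t<6p\beta^2\,\frac{1+4\beta}{1+(p-2)\beta}\le\beta^2\,\frac{60p}{p+4}.$$
The last step holds because the fraction in the middle is nondecreasing in $\beta$ when $p\le6$.

Thus $60p>(p+4)(12+8p+p^2)$, that is, $16p>p^3+12p^2+48$. This is impossible, since $12p^2+48\ge48p$. So (13) holds, and Theorem 2 is proved. ∎

## 5. Proof of Theorem 1

Put $(\alpha,\beta)=(\frac12,\frac18)$ for $\mathrm{SO}(n)$, and $(\alpha,\beta)=(1,\frac16)$ for $\mathrm U(n)$. The energies of the first column perform the Dirichlet($\alpha$) energy process. By Lemma 4,
$$\operatorname{gap}_G\le\lambda_2^G=\min\{\lambda_{\rm RW},\mu_\beta\}.\tag{18}$$

For $\mathrm U(n)$, the reduction to torus-invariant functions (Step 2) and the containment of the $S_n$-spectrum (Step 1) are due to Alon and Puder [AP]. We give direct proofs for both groups.

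**Step 1: $\operatorname{gap}_G\le\lambda_{\rm IP}$.** For $\sigma\in S_n$, let
$$f_\sigma(g)=\frac{\operatorname{sgn}\sigma}{\det g}\prod_ig_{i,\sigma(i)} .$$
These functions sum to $1$. Evaluating them at signed permutation matrices in $G$ shows that they are linearly independent.

For a map $\pi:B\to B$, put
$$m(\pi)=\int_{G_B}(\det U)^{-1}\prod_{i\in B}U_{i,\pi(i)}\,dU .$$
Conjugation by the sign change of a coordinate $l\in B$ preserves Haar measure on $G_B$. It multiplies the integrand by $(-1)^{1+|\pi^{-1}(l)|}$. So $m(\pi)=0$ unless $\pi$ is a permutation.

If $\pi$ is a permutation, right multiplication by a signed permutation matrix of determinant one gives $m(\pi)=\operatorname{sgn}(\pi)\,m(\mathrm{id})$. Since $\sum_\pi\operatorname{sgn}(\pi)m(\pi)=1$, we get $m(\pi)=\operatorname{sgn}(\pi)/|B|!$. Expanding $f_\sigma(Ug)$ now gives
$$P_Bf_\sigma=\frac1{|B|!}\sum_{\pi\in\operatorname{Sym}(B)}f_{\sigma\pi^{-1}} .$$
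So on the span of the $f_\sigma$, the operator $\Delta$ acts as $A$ does in the regular representation.

**Step 2: nontrivial characters.** Let $T$ be the group of diagonal matrices in $G$. It normalizes each $G_B$, so left translation by $T$ commutes with each $P_B$. Decompose complex $L^2(G)$ according to the characters $\chi$ of $T$. The projection $P_B$ vanishes on the $\chi$-component unless $\chi$ is trivial on $T\cap G_B$.

Let $\chi$ be nontrivial. We attach to it a nonempty proper subset $C\subset[n]$.

- For $\mathrm{SO}(n)$, choose $C$ so that $\chi(t)=\prod_{i\in C}t_i$.
- For $\mathrm U(n)$, write $\chi(t)=\prod_it_i^{m_i}$, and take $C=\{i\}$ with $m_i\ne0$.

In both cases, $\chi$ is nontrivial on $T\cap G_B$ whenever $B$ meets both $C$ and its complement. So on the $\chi$-component, $\Delta$ is at least the total weight of these blocks. That weight is at least $\lambda_{\rm RW}$, as one sees by testing $A$ on the centred indicator of $C$.

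**Step 3: the trivial character.** Let $H$ be the space of real, left $T$-invariant functions in $L^2(G)$. The monomial matrices in $G$ act on $H$ through their quotient by $T$, which is $S_n$.

Axioms 1 and 3 are clear. Axiom 2 holds because the transposition $(ij)$ has a representative in $G_{ij}$. The subgroups $G_e$ with $e\subseteq B$ generate $G_B$. Hence the two definitions of $P_B$ agree, and $H_0$ consists of the constants.

To check $(\mathrm L_3)$ we use two known three-site gaps, from [CCL, Section 3] and [C, Theorem 1.1 and Section 2.2]:

- for the Kac walk on $S^2$, $\lambda(3)=5/12$, so $K_3$ has gap $5/4$;
- for the Dirichlet(1) energy process (the "flat Kac model"), $\lambda(3)=4/9$, so $K_3$ has gap $4/3$.

In each case the gap equals $1+2\beta$.

Decompose $L^2(G)$ into irreducible representations $W$ of $G_{[3]}$. Each $W$ is preserved by $K_3$, and the component in $W$ of any $h\in H$ is fixed by $T\cap G_{[3]}$.

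If $W$ has no nonzero $G_{12}$-fixed vector, then by conjugacy it has none for $G_{13}$ or $G_{23}$. In that case $K_3=3I$ on $W$.

Otherwise, by Frobenius reciprocity, $W$ embeds in $L^2(G_{[3]}/G_{12})$. This is $L^2$ of the unit sphere in $\mathbb R^3$ or in $\mathbb C^3$. In the real case, $K_3$ acts there as the operator of the Kac walk. In the complex case, the torus-invariant functions are the functions of the three energies, and $K_3$ acts on them as the operator of the flat Kac model.

In all cases $K_3^2\ge(1+2\beta)K_3$ on the vectors of $W$ fixed by $T\cap G_{[3]}$. This proves $(\mathrm L_3)$. Since $\beta\le1/6$, Theorem 2 gives
$$\Delta\ge\min\{\lambda_{\rm IP},\mu_\beta\}\quad\text{on }H_0^\perp\subset H$$
for every hypergraph.

**Conclusion.** Steps 2 and 3 give $\operatorname{gap}_G\ge\min\{\lambda_{\rm IP},\mu_\beta\}$. Step 1 and (18) give the reverse inequality. Since $\lambda_{\rm IP}\le\lambda_{\rm RW}$,
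$$\operatorname{gap}_G=\min\{\lambda_{\rm IP},\mu_\beta\}=\min\{\lambda_{\rm IP},\lambda_2^G\}.$$
For graphs, (2) and (18) show that this equals $\lambda_2^G$. ∎

Alon and Puder also allow blocks of size one in $\mathrm U(n)$. Such blocks add a nonnegative operator that vanishes on $T$-invariant functions. The gap is attained by a $T$-invariant function, so Theorem 1 is unchanged.

## 6. Proof of Theorem 3, and examples

*Proof of Theorem 3.* The model is a collision system. Carlen, Geronimo and Loss [CGL, Theorem 1.1, uniform redirection] proved that $K_r$ has gap $r/3$ on $L^2(X_r)$ for every $r\ge3$. In particular, $H_0$ consists of the constants.

Condition on $v_{r+1},\dots,v_n$. The first $r$ velocities are then uniform on $X_r$, up to a translation and a dilation, and both commute with collisions. So $(\mathrm L_r)$ holds with $\kappa_r=r/3$, that is, with
$$\beta=\frac{r-3}{6(r-2)}<\frac16 .$$

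Take $r=\lfloor n/2\rfloor+1$. For $n=6,7$ we have $r=4$ and $\beta=1/12$, and (12) reads $5\le\frac{20}3$ and $\frac{11}2\le\frac{25}2$ respectively. For $n\ge8$,
$$(r-1)\kappa_n\le\frac{n(n+1)}6\le\frac{(n-2)^2}3\le(n-2)(n-r)(1-2\beta).$$
So (12) holds for all $n\ge6$. Proposition 9, (2) and Lemma 5(a) give
$$\operatorname{gap}\ge\frac{2\kappa_n}n\lambda_{\rm RW}=\frac2{3n}\Big(n+1-\frac{n-2}{r-2}\Big)\lambda_{\rm RW}\ge\frac23\Big(1-\frac2n\Big)\lambda_{\rm RW}.$$

For the upper bound, consider the functions $\sum_i\varphi_iv_i^{(1)}$ with $\sum_i\varphi_i=0$, where $v_i^{(1)}$ is the first component of $v_i$. On these, $\Delta$ acts by $\varphi\mapsto A\varphi$. ∎

**Optimality of Theorem 2.** Let $0<\beta<1/4$, and choose $\alpha$ with $\beta=\alpha/(4\alpha+2)$. By [CQS, Theorem 1.1], the gap of the Dirichlet($\alpha$) energy process is attained in degree at most two. By Lemma 4, it equals $\min\{\lambda_{\rm RW},\mu_\beta\}$.

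On the triangle with unit weights, $\lambda_{\rm RW}=3/2$ and $\Lambda\mathbf 1=(1+2\beta)\mathbf 1$. By Lemma 5(a), the gap there is $1+2\beta$. So this system satisfies $(\mathrm L_3)$, and it attains the first bound in (4) on every graph.

**The star.** Consider the walk on $\mathrm{SO}(n)$ that rotates each coordinate plane $(1,j)$ at rate one. Here $\lambda_{\rm RW}=1/2$.

The eigenvector of Lemma 5 can be averaged over permutations of the leaves. The vector $d$ then takes one value on centre–leaf pairs and one value on leaf–leaf pairs. With $m=n-2$ and $\beta=1/8$, formula (7) shows that $\Gamma\Lambda\Gamma^{-1}$ acts on these two values by
$$\begin{pmatrix}1+5m/8&-m/2\\-3/4&1\end{pmatrix}.$$
Theorem 1 therefore gives
$$\operatorname{gap}_{\mathrm{SO}(n)}=\min\Big\{\frac12,\ 1-\frac{\sqrt{25m^2+96m}-5m}{16}\Big\}.$$
This equals $1/2$ for $n\le6$, is smaller than $1/2$ for $n\ge7$, and tends to $2/5$ as $n\to\infty$.
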